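\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\ip}[2]{\left\langle #1, #2 \right\rangle}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\poly}{\mathrm{poly}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\title{A Nearly Optimal Separation of\\ Set-Multilinear Circuits and Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give an explicit $N$-variate polynomial that has set-multilinear circuits of polynomial size, and whose smallest set-multilinear algebraic branching program, over any field, has size $N^{\Theta(\log N/(\log\log N)^{3/2})}$. The gap between these models is never more than $N^{O(\log N)}$. The same separation holds between read-once parity circuits and read-once parity branching programs whose variables are words of logarithmic length.
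\end{abstract}

\section{Introduction}

Formulas, branching programs and circuits are the three basic models of algebraic computation. In the multilinear and set-multilinear settings they are quasi-polynomially related: a circuit of size $\poly(N)$ can be turned into a formula, and so into an algebraic branching program (ABP), of size $N^{O(\log N)}$ \cite{RY08,AR16}. For multilinear formulas this loss is necessary \cite{Raz06,DMPY12}. Whether it is necessary for branching programs is a long-standing question. It is necessary for monotone programs \cite{HY16}, and strong lower bounds are known for set-multilinear programs that are sums of programs with a fixed order \cite{CKSS24}. The difficult programs are those that use cancellations and also choose the order of the variables as they go. For multilinear programs of this kind, the standard rank method cannot give any super-polynomial bound \cite{FLSY26,Ren26}.

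The question has a boolean side as well. Volk \cite{Vol26} observed that a read-once parity branching program is a multilinear ABP over $\F_2$, and deduced an $\tilde\Omega(n^2)$ lower bound for this boolean model from the circuit lower bound of \cite{AKV20}.

In November 2026, Anthropic and OpenAI announced super-polynomial lower bounds for general algebraic circuits. The strongest has the form $N^{\Omega(\log N/(\log\log N)^2)}$; see the account in \cite{Raz26}. A circuit lower bound applies to branching programs too, but it says nothing about polynomials that have small circuits. We use one of the tools behind these results, OpenAI's Euclidean pricing of tensors \cite{OAI26}, to determine the cost of simulating set-multilinear circuits by branching programs, up to a factor of $(\log\log N)^{3/2}$ in the exponent. The models are defined in Section~\ref{sec:models}.

\begin{theorem}
\label{thm:algebraic}
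There is an explicit family of set-multilinear polynomials $P$, with coefficients in $\set{0,1}$, such that the following holds over every field. Let $N$ be the number of variables.
\begin{enumerate}
\item $P$ has a set-multilinear circuit of size $\poly(N)$.
\item The smallest set-multilinear ABP for $P$ has size $N^{\Theta(\log N/(\log\log N)^{3/2})}$.
\item For some constant $c>0$, every set-multilinear ABP for $P$ with at most $N^{c\log N/(\log\log N)^{3/2}}$ distinct read sets has size $2^{N^{\Omega(1)}}$.
\end{enumerate}
\end{theorem}

The read set of a node is the set of blocks of variables that are read before it. The last item thus says that even a stretched-exponential number of nodes cannot make up for a shortage of read sets.

\subsection{Read-Once Parity Branching Programs}

For the boolean statement we let the variables range over an alphabet $[q]$, as in the $R$-way branching programs of Borodin and Cook \cite{BC82}.

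\begin{definition}
\label{def:parity}
A \emph{parity branching program} ($\oplus$-BP) over $[q]$ is an acyclic directed multigraph in which every node lies on a path from a designated source to a designated sink. An edge is either unlabeled or carries a test ``$\xi_i\in A$'', where $\xi_i$ is a variable and $A\subseteq[q]$. The output on $\xi\in[q]^n$ is the parity of the number of source-to-sink paths all of whose tests are passed by $\xi$. The size is the number of edges.

A variable is \emph{open} at a node $v$ if it is tested both on some path that ends at $v$ and on some path that starts at $v$. The \emph{overlap} of the program is the largest number of variables that are open at one node. The program is \emph{read-once} if its overlap is $0$, that is, if no path tests a variable twice.
\end{definition}

The corresponding circuit model is the \emph{read-once parity circuit}. It applies $\oplus$ and $\wedge$ gates to tests, and the inputs of each $\wedge$ gate must involve disjoint sets of variables.

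\begin{theorem}
\label{thm:boolean}
There is an explicit family of functions $f:[q]^n\to\set{0,1}$, with $q\le n$, that have read-once parity circuits of size $\poly(n)$, and such that every read-once $\oplus$-BP computing $f$ has size
\[
n^{\Omega(\log n/(\log\log n)^{3/2})}.
\]
The lower bound holds for all $\oplus$-BPs of overlap at most $n^{1/5}$. Up to the constant in the exponent, it is attained by a deterministic read-once program.
\end{theorem}

The function is simple: it checks that a given map is an isomorphism between two rooted trees with labeled leaves. For non-deterministic read-once programs, in which paths cannot cancel, a quasi-polynomial separation of this type is due to Razgon \cite{Razgon15}.

We should say what Theorem~\ref{thm:boolean} does not give. If each variable is written as a word of $\log q$ bits, then a $\oplus$-BP on bits is a special case of Definition~\ref{def:parity}. The theorem applies to it, however often it reads each bit, provided that at most $n^{1/5}$ words are open at any node. A program that is read-once on bits may keep many more words open, and such programs are not covered. In particular, we do not solve Jukna's problem of proving an exponential lower bound for read-once $\oplus$-BPs \cite[Research Problem 16.14]{Juk12}.

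\subsection{Technique}

Place the indices of a tensor at points of a Euclidean space. The pricing theorem of \cite{OAI26}, which we use as a black box, assigns a price to the placed tensor. A \emph{wire} $\sum_{a\in[q]}X_aY_a$ costs its length times $\log q$. A sum of tensors costs at most as much as its most expensive summand, plus a fee proportional to the logarithm of the number of summands.

Our polynomial restricts to a product of wires in many ways. We choose one at random and put the two ends of each wire at random antipodal points. A segment of a path in the program typically reads many ends without their partners. Its polynomial can be produced at a single point, and moving that point slightly towards these ends lowers the price by $\Omega(\log q)$. This shortening argument, in which a linear saving is weighed against a quadratic loss, comes from the recent circuit lower bounds; see \cite{Raz26,NW26} and the references there.

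On its own, the argument gives only a polynomial bound. If the program has $K$ read sets, then naming a segment takes about $\log K$ bits, and the fee exceeds the saving once $K$ is a large power of $q$. Our main step reduces the fee by almost a factor of $\log N$. A read set records the choices that the program has made at all time scales at once, and there are $\Omega(\log N/\log\log N)$ well-separated scales. We show in Section~\ref{sec:predictable} that every path therefore has an interval in which the segments can be named \emph{approximately} with only $O(\log K\cdot\log\log N/\log N)$ bits each.

In Section~\ref{sec:random} we choose the wires and their positions. In Section~\ref{sec:lower} we pay the full fee for the approximate names only. The exact read sets, and then the nodes, are paid for after the indices have been moved much closer together, where fees are low.

\section{Set-Multilinear ABPs and Parity Branching Programs}
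\label{sec:models}

Suppose that the variables are partitioned into \emph{blocks}. A polynomial is \emph{set-multilinear} in a collection of blocks if each of its monomials is a product of exactly one variable from each of these blocks. A circuit is set-multilinear if each gate is set-multilinear in some collection of blocks, where a sum gate has the same collection as its inputs, and a product gate has the disjoint union of their collections.

\begin{definition}
A \emph{set-multilinear ABP} over a field $\F$ is a graph as in Definition~\ref{def:parity}, in which each edge is labeled by a constant or by a linear form in one block. In the second case the edge \emph{reads} that block. Every source-to-sink path must read every block exactly once. The \emph{weight} of a path is the product of its labels, and the ABP computes the sum of the weights of its source-to-sink paths. The size is the number of edges.

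All paths from the source to a node $v$ read the same set of blocks. We call it the \emph{read set} of $v$.
\end{definition}

Logarithms are in base $2$. Let $q$ be a sufficiently large power of two, and let $\lambda=\log q$. All asymptotic notation refers to $q\to\infty$, with absolute constants. Let $L$ be the largest power of two with
\begin{equation}
\label{eq:L}
L\le\frac{\lambda}{100\sqrt{\log\lambda}},\qquad\text{and put}\qquad r=\left\lceil\frac{\lambda}{\log L}\right\rceil,\qquad d=L^r.
\end{equation}
Then $q\le d<qL$, $r=o(L)$, and $Lr=\Theta(\lambda^2/(\log\lambda)^{3/2})$.

Consider the complete $L$-ary tree of depth $r$. Its vertices are the strings over $[L]$ of length at most $r$, and it has $d$ leaves. An automorphism $\pi$ of this rooted tree is given by one permutation of $[L]$ for each internal vertex. For a non-root vertex $u$, let $\pi_u$ be the last letter of $\pi(u)$. These letters determine $\pi$.

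\begin{definition}
\label{def:hard}
The function $f$ has variables $x_u,y_u\in[q]$ for every leaf $u$, and $z_u\in[q]$ for every non-root vertex $u$. It equals $1$ if and only if there is an automorphism $\pi$ such that $z_u=\pi_u$ for all non-root $u$, and $x_u=y_{\pi(u)}$ for all leaves $u$.

Give each variable of $f$ a block of $q$ indeterminates. The polynomial $P$ is the set-multilinear polynomial whose coefficients are the values of $f$:
\[
P=\sum_{\pi}\ \prod_{u\text{ non-root}}Z_{u,\pi_u}\ \prod_{u\text{ leaf}}\Big(\sum_{a\in[q]}X_{u,a}Y_{\pi(u),a}\Big).
\]
\end{definition}

The function $f$ is computable in polynomial time. It has $n$ variables, where $3d\le n\le4d$, and $P$ has $N=nq$ variables. So $\log n$ and $\log N$ are both $\Theta(\lambda)$. Set
\[
h=L/2000,\qquad J=\lfloor r/20\rfloor.
\]
All our lower bounds follow from the next theorem, which is proved in Sections~\ref{sec:predictable}--\ref{sec:lower}.

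\begin{theorem}
\label{thm:core}
Over any field, a set-multilinear ABP that computes $P$ and has at most $2^{hJ}$ distinct read sets has more than $2^{d^{1/4}}$ nodes.
\end{theorem}

\subsection{Upper Bounds by Dynamic Programming}

\begin{claim}
\label{cl:circuit}
$P$ has a set-multilinear circuit of size $\poly(q)$.
\end{claim}

\begin{proof}
We compute a polynomial $P_{u,v}$ for each pair of vertices of the same depth. For leaves, let $P_{u,v}=\sum_aX_{u,a}Y_{v,a}$. For internal vertices, let $Q_{u,v,\emptyset}=1$, and for a set $I\subseteq[L]$ of size $i\ge1$ let
\[
Q_{u,v,I}=\sum_{j\in I}Q_{u,v,I\setminus\set{j}}\cdot Z_{ui,j}\cdot P_{ui,vj}.
\]
Put $P_{u,v}=Q_{u,v,[L]}$. By induction, $P_{u,v}$ is the analog of $P$ for the isomorphisms from the subtree of $u$ to the subtree of $v$. At the root we get $P$.

Every summand of $Q_{u,v,I}$ uses the $X$- and $Z$-blocks in the subtrees of $u1,\dots,ui$ and the $Y$-blocks in the subtrees of $vj$ for $j\in I$, each once. So the circuit is set-multilinear. Its size is $O(d^2(q+L2^L))$, and $2^L\le q$.
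\end{proof}

\begin{claim}
\label{cl:program}
$f$ has a deterministic read-once program, and $P$ has a set-multilinear ABP, of size $2^{Lr}\poly(q)$.
\end{claim}

\begin{proof}
Traverse the tree depth first. On entering a non-root vertex $u$, read $z_u$, and continue only if it is a letter of $[L]$ that no earlier sibling has used. At a leaf $u$, read $x_u$, and then check that $y_{\pi(u)}$ has the same value. It suffices to remember the position in the traversal, the image of the current vertex, one element of $[q]$, and the set of used letters at each of the $r$ levels. Every accepting path reads each variable exactly once. Replacing each test ``the variable equals $a$'' by the $a$-th indeterminate of its block gives the ABP.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebraic}]
The upper bounds are Claims~\ref{cl:circuit} and~\ref{cl:program}. Since $hJ=\Theta(Lr)$ and $d=N^{\Omega(1)}$, the third item is Theorem~\ref{thm:core}. That theorem also shows that any set-multilinear ABP for $P$ has more than $\min\{2^{hJ},2^{d^{1/4}}\}=2^{hJ}$ nodes, which gives the lower bound in the second item.
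\end{proof}

\subsection{From the Boolean Model to the Algebraic Model}

The next claim extends the observation of \cite{Vol26} to programs with open variables. The values of these variables can be stored in the nodes, without creating new read sets.

\begin{claim}
\label{cl:transfer}
Suppose that $f$ has a $\oplus$-BP of size $s$ and overlap $\omega$. Then $P$ has a set-multilinear ABP over $\F_2$ with at most $(s+1)(n+1)$ read sets and at most $(s+1)(n+2)q^{2\omega+1}$ nodes.
\end{claim}

\begin{proof}
Write $\xi_1,\dots,\xi_n$ for the variables of $f$, and $\Xi_{i,1},\dots,\Xi_{i,q}$ for the block of $\xi_i$. For a node $v$, let $R_v$ be the set of variables tested on some path that ends at $v$, and let $O_v\subseteq R_v$ be the set of variables open at $v$. Attach a new sink to the old one by an unlabeled edge. For the new sink, let $R_v$ contain all the variables and let $O_v=\emptyset$.

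The ABP has a node $(v,\alpha)$ for each $v$ and each $\alpha\in[q]^{O_v}$. Consider an edge $e$ from $u$ to $v$. Let $W$ consist of $O_u\cup O_v$ and the variable tested by $e$, if any. Then $R_u\cup W\subseteq R_v$. Also $W\cap R_u=O_u$, because every variable in $W$ is tested on some path that starts at $u$. For every $\beta\in[q]^W$ that passes the test of $e$ (if there is one), add a new path from $(u,\beta|_{O_u})$ to $(v,\beta|_{O_v})$. It starts with an edge labeled $1$, and then reads the blocks of the variables $\xi_i\in R_v\setminus R_u$ in increasing order of $i$. The label is $\Xi_{i,\beta_i}$ if $\xi_i\in W$, and $\sum_a\Xi_{i,a}$ otherwise. Finally, delete the nodes that lie on no source-to-sink path.

The result is set-multilinear, and $(v,\alpha)$ has read set $R_v$. Each of the $s+1$ edges contributes at most $n+1$ read sets and at most $(n+2)q^{2\omega+1}$ nodes.

Fix an input $\xi$, set $\Xi_{i,\xi_i}=1$ for every $i$, and set the other indeterminates to $0$. By induction along a path, its weight is non-zero only if each of its assignments $\beta$ is a restriction of $\xi$, and in that case the weight is $1$. So the paths of non-zero weight correspond bijectively to the paths of the $\oplus$-BP whose tests are passed by $\xi$. Hence the coefficient of $\prod_i\Xi_{i,\xi_i}$ is $f(\xi)$, and the ABP computes $P$.
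\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boolean}]
Over $\F_2$, replacing indeterminates by equality tests turns the circuit of Claim~\ref{cl:circuit} into a read-once parity circuit for $f$. The deterministic program is given by Claim~\ref{cl:program}. Suppose that $f$ has a $\oplus$-BP of size $s$ and overlap at most $n^{1/5}$, with $(s+1)(n+2)\le2^{hJ}$. Claim~\ref{cl:transfer} gives an ABP with at most $2^{hJ}$ read sets and at most $2^{hJ+(2n^{1/5}+1)\lambda}\le2^{d^{1/4}}$ nodes. This contradicts Theorem~\ref{thm:core}.
\end{proof}

\section{Every Path Has a Predictable Interval}
\label{sec:predictable}

From now on, assume towards a contradiction that $P$ is computed by a set-multilinear ABP with at most $2^{hJ}$ read sets and at most $2^{d^{1/4}}$ nodes.

We call the $X$- and $Y$-blocks \emph{legs}, and write $U$ for the set of all $2d$ legs. Let $\cS$ be the family of intersections of read sets with $U$, and let $K=|\cS|$. Then
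\[
\log K\le hJ\le L^2.
\]
A source-to-sink path defines a chain $C_0\subset C_1\subset\dots\subset C_{2d}$ of members of $\cS$, where $C_t$ consists of the first $t$ legs that it reads. We refer to $t$ as \emph{time}. Put
\[
m=L^2,\qquad\varepsilon=L^{-7},\qquad k_j=L^{r-2-9j}/64\quad(0\le j\le J).
\]
The $k_j$ are integers, and
\begin{equation}
\label{eq:scales}
mk_0\le2d,\qquad mk_{j+1}=\varepsilon k_j,\qquad k_j\ge d^{0.54}.
\end{equation}
At scale $j$ we look at a time interval made of $m$ pieces of length $k_j$. For $S\in\cS$, let
\[
N_j(S)=\big|\set{S'\in\cS:\ |S\sd S'|\le mk_j}\big|.
\]

\begin{definition}
Let $j<J$ and $S\in\cS$. A set $M\in\cS$ is \emph{$(j,S)$-popular} if $|M\sd S|\le(m-1)k_j$ and $N_{j+1}(M)\ge2^{-h}N_j(S)$.
\end{definition}

\begin{claim}
\label{cl:clusters}
The $(j,S)$-popular sets can be partitioned into at most $2^h$ \emph{clusters}, so that $|M\sd M'|\le4\varepsilon k_j$ whenever $M$ and $M'$ are in the same cluster.
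\end{claim}

\begin{proof}
Measure distances in $\cS$ by the size of the symmetric difference. Take a maximal collection of popular sets with pairwise distances greater than $2\varepsilon k_j$. The balls of radius $\varepsilon k_j=mk_{j+1}$ around them are disjoint, and lie in the ball of radius $mk_j$ around $S$. Each contains at least a $2^{-h}$ fraction of that ball, so the collection has at most $2^h$ members. By maximality, every popular set can be assigned to a member at distance at most $2\varepsilon k_j$.
\end{proof}

Fix such a partition for every $j$ and $S$. Given a path, run the following procedure, starting from the state $(j,a)=(0,0)$.
\begin{quote}
In state $(j,a)$, inspect the sets $C_{a+ik_j}$ for $1\le i\le m-1$. If all of them are $(j,C_a)$-popular, stop. Otherwise, take the least $i$ for which this fails, and move to the state $(j+1,\,a+ik_j)$.
\end{quote}
The \emph{interval} of the state $(j,a)$ is $[a,a+mk_j]$. By \eqref{eq:scales}, the first interval lies in $[0,2d]$, and each later interval lies within a single piece of the preceding one.

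\begin{claim}
The procedure stops at some scale $j<J$.
\end{claim}

\begin{proof}
Every inspected set is within distance $(m-1)k_j$ of $C_a$. So a move from $(j,a)$ to $(j+1,a')$ means that $N_{j+1}(C_{a'})<2^{-h}N_j(C_a)$. After $J$ moves we would have $1\le N_J(C_a)<2^{-hJ}K\le1$.
\end{proof}

Suppose that the procedure stops at $(j,a)$, and let $M_i=C_{a+ik_j}$. The \emph{trace} of the path is the tuple $\theta=(j;M_0,\dots,M_m)$. Its \emph{pieces} are the disjoint sets $B_i=M_i\setminus M_{i-1}$, $1\le i\le m$, each of size $k_j$. The \emph{type} of the trace, and of the path, consists of $j$, $M_0$, $M_m$, and the clusters of $(j,M_0)$-popular sets that contain $M_1,\dots,M_{m-1}$.

A type has at most $K^m$ traces. On the other hand, there are few types. Since $\log K\le L^2=o(mL)$,
\begin{equation}
\label{eq:types}
\text{the number of types is at most }JK^2\,2^{hm}\le2^{mL/1000}.
\end{equation}
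For every type that occurs, fix one trace $(j;M_0^*,\dots,M_m^*)$ of that type. We call its pieces $B_1^*,\dots,B_m^*$ the \emph{reference pieces}. Every trace of the type satisfies
\begin{equation}
\label{eq:close}
M_0=M_0^*,\qquad M_m=M_m^*,\qquad|M_i\sd M_i^*|\le4\varepsilon k_j\quad\text{for all }i.
\end{equation}

Sorting the paths by trace preserves the product structure of the program. For a path, let $v_t$ be its first node at which $t$ legs have been read.

\begin{lemma}
\label{lem:product}
Substitute constants for the $Z$-variables. Fix a trace $\theta=(j;M_0,\dots,M_m)$ and nodes $w_0,\dots,w_m$, and let $a=|M_0|$. The total weight of the paths that have trace $\theta$, and satisfy $v_{a+ik_j}=w_i$ for all $i$, is a product $G_0G_1\cdots G_m$. Here $G_i$ is set-multilinear in $B_i$ for $i\ge1$, and $G_0$ is set-multilinear in the remaining legs.
\end{lemma}

\begin{proof}
We may assume that such a path exists. Cut it at $w_0,\dots,w_m$ into a prefix, $m$ middle segments and a suffix. Replace the $i$-th middle segment by any path from $w_{i-1}$ to $w_i$ whose last edge reads a leg. We claim that the new path satisfies the same conditions.

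The nodes $v_{a+ik_j}$ and the sets $M_i$ are unchanged, and so are the sets $C_t$ for $t\le a$ and for $t\ge a+mk_j$. The interval $[a,a+mk_j]$ lies within a single piece at each earlier scale. So until it reaches the state $(j,a)$, the procedure looks only at sets that are unchanged. It therefore reaches this state on the new path too, and stops there with trace $\theta$.

It follows that the paths in question form a Cartesian product of a set of (prefix, suffix) pairs and $m$ sets of middle segments. Let $G_0,\dots,G_m$ be the total weights of these $m+1$ sets.
\end{proof}

\section{A Random Restriction and a Random Placement}
\label{sec:random}

Given an automorphism $\pi$, set $Z_{u,\pi_u}=1$ for every $u$, and set the other $Z$-variables to $0$. This turns $P$ into
\[
T=\prod_{u\text{ leaf}}\Big(\sum_{a\in[q]}X_{u,a}Y_{\pi(u),a}\Big).
\]
We keep the edges whose labels become zero, so the traces, types and reference pieces do not depend on $\pi$. The legs $X_u$ and $Y_{\pi(u)}$ are called \emph{partners}. A leg in a set $B\subseteq U$ is \emph{unmatched in $B$} if its partner is not in $B$.

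\begin{lemma}
\label{lem:unmatched}
There is an automorphism $\pi$ such that, for every type, at least $m/3$ of its reference pieces $B_i^*$ contain at least $|B_i^*|/4$ unmatched legs.
\end{lemma}

\begin{proof}
Choose $\pi$ uniformly at random, and fix a type. Its pieces have size $k=L^g/64$ for an integer $1\le g\le r$. Call a leaf $u$ \emph{bad} if $X_u$ and $Y_{\pi(u)}$ lie in the same reference piece. We first bound the number of bad leaves.

Condition on the images of all vertices of height at least $g$, where leaves have height $0$. Let $W$ be the set of vertices of height $g-1$ whose last letter is at most $L/2$. Each $w\in W$ has $b=L^{g-1}$ leaves below it. Let $a_w$ be the number of these leaves $u$ for which $X_u$ lies in some reference piece, and let $\beta_w\le b$ be the number of bad ones. Note that $\sum_wa_w\le mk$.

Reveal $\pi$ on the subtrees of the vertices $w\in W$, one at a time. Given everything revealed before, $\pi(w)$ is uniform among at least $L/2$ vertices, and the map below $w$ is uniform. So each leaf below $w$ has an image that is uniform among at least $L^g/2$ leaves. It is therefore bad with probability at most $2k/L^g=1/32$, and the conditional expectation of $\beta_w$ is at most $a_w/32$.

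Since $e^x\le1+(e-1)x$ on $[0,1]$, the conditional expectation of $\exp(\beta_w/b)$ is at most $\exp((e-1)a_w/(32b))$. We have $mk/b=mL/64$, so Markov's inequality gives
\[
\Pr\Big[\sum_{w\in W}\beta_w\ge\frac{mk}{8}\Big]\le\exp\Big(-\Big(\frac18-\frac{e-1}{32}\Big)\frac{mL}{64}\Big)\le e^{-mL/1000}.
\]
The same bound holds for the vertices of height $g-1$ whose last letter exceeds $L/2$. By \eqref{eq:types} and a union bound, there is a $\pi$ for which every type has at most $mk/4$ bad leaves.

Each bad leaf accounts for two matched legs, so at least $mk/2$ legs are unmatched in their reference pieces. If fewer than $m/3$ pieces had at least $k/4$ unmatched legs, the total would be less than $\frac m3\cdot k+\frac{2m}3\cdot\frac k4=\frac{mk}2$.
\end{proof}

Fix this $\pi$. We next place the legs in $\R^D$, where $D=L^3$. Let $e_1,\dots,e_D$ be the standard basis. For a map $\phi:U\to\R^D$ and a set $B\subseteq U$, write $p(B)=\sum_{\ell\in B}\phi(\ell)$.

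\begin{lemma}
\label{lem:placement}
There is a map $\phi:U\to\set{\pm e_1,\dots,\pm e_D}$ that sends partners to opposite vectors, such that the following hold for all $S,S'\in\cS$.
\begin{enumerate}
\item $\norm{p(S)-p(S')}\le D\sqrt{2|S\sd S'|}$.
\item If $S'\setminus S$ contains exactly $\nu$ unmatched legs and $\nu\ge\sqrt d$, then $\norm{p(S'\setminus S)}\ge\sqrt\nu/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each leaf $u$, choose the axis and the sign of $\phi(X_u)$ uniformly and independently, and put $\phi(Y_{\pi(u)})=-\phi(X_u)$. Fix $S\ne S'$.

We have $p(S)-p(S')=\sum_u\alpha_u\phi(X_u)$, where $|\alpha_u|\le2$ and $\sum_u|\alpha_u|\le|S\sd S'|$. So $\sum_u\alpha_u^2\le2|S\sd S'|$. Given the axes, Hoeffding's inequality shows that each coordinate exceeds $\sqrt{2D|S\sd S'|}$ in absolute value with probability at most $2e^{-D/2}$. Hence the first item fails with probability at most $2De^{-D/2}$.

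In the second item the matched legs cancel, and $p(S'\setminus S)$ is a sum of $\nu$ independent random signed basis vectors. By the Chernoff bound, every axis is chosen at least $\nu/(2D)$ times, except with probability $De^{-\nu/(8D)}$. Condition on such a choice of axes. The coordinates are then independent sums of random signs. Such a sum $\sigma$ satisfies $\E\sigma^4\le3(\E\sigma^2)^2$, so the Paley--Zygmund inequality gives $\Pr[\sigma^2\ge\E\sigma^2/4]\ge3/16$. By Hoeffding's inequality, this event occurs in at least $D/8$ coordinates, except with probability $e^{-D/128}$. In that case
\[
\norm{p(S'\setminus S)}^2\ge\frac D8\cdot\frac{\nu}{8D}=\frac\nu{64}.
\]

Each pair thus fails with probability $e^{-\Omega(L^3)}$, and there are at most $K^2\le2^{2L^2}$ pairs.
\end{proof}

Fix this $\phi$. Every piece is a difference of two members of $\cS$, and $k_j/4\ge\sqrt d$. So the two lemmas show that, for every type of scale $j$,
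\begin{equation}
\label{eq:active}
\norm{p(B_i^*)}\ge\sqrt{k_j}/16\qquad\text{for at least $m/3$ values of $i$.}
\end{equation}

\section{The Lower Bound}
\label{sec:lower}

\subsection{Euclidean Prices}

We identify a set-multilinear polynomial with its tensor of coefficients, which has one index for each block. A product of polynomials in disjoint collections of blocks is then a tensor product. A \emph{placement} of a tensor maps each index to a point of $\R^D$, called its \emph{site}. Several indices may share a site. The normalized mean width of a finite set $A\subseteq\R^D$ is
\[
\delta(A)=\sqrt{2\pi}\cdot\E\max_{a\in A}\ip{\gamma}{a},
\]
where $\gamma$ is a standard Gaussian vector. The following theorem is the only non-elementary result that we use. We take its formulation from \cite[Definition 4.6 and Theorem 2]{Raz26}.

\begin{theorem}[Euclidean pricing \cite{OAI26}]
\label{thm:price}
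For every field $\F$ and every $D$, there is a function that assigns a price $H(G;\psi)\in[0,\infty)\cup\set{-\infty}$ to each tensor $G$ over $\F$ with a placement $\psi$ in $\R^D$, and has the following properties.
\begin{enumerate}
\item The price of a tensor product of placed tensors is the sum of their prices.
\item The price does not change if indices at the same site are merged, or if indices of dimension one are added or removed. It does not increase if a linear map is applied to the merged index at a site.
\item The $q\times q$ identity matrix, with its two indices at the sites $a$ and $b$, has price $\norm{a-b}\log q$. A tensor with all its indices at one site has price at most $0$.
\item If $G_1,\dots,G_M$ have the same format, and $A$ is the set of sites of $\psi$, then
\[
H\Big(\sum_{i=1}^MG_i;\psi\Big)\le\max_iH(G_i;\psi)+\delta(A)\log M.
\]
\end{enumerate}
\end{theorem}

We refer to the last item as the \emph{sum rule}. It is immediate from the definition that $\delta$ is monotone under inclusion, and that $\delta(\rho A+A')=\rho\,\delta(A)+\delta(A')$ for $\rho\ge0$. The usual bound on the maximum of Gaussian variables gives
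\begin{equation}
\label{eq:width}
\delta(A)\le4\sqrt{\ln|A|}\cdot\max_{a\in A}\norm a.
\end{equation}
We also need the cost of moving indices (compare \cite[Lemma 5.2]{Raz26}).

\begin{claim}
\label{cl:move}
If $G$ is set-multilinear in $U$, and $\psi,\psi':U\to\R^D$ are placements, then
\[
H(G;\psi)\le H(G;\psi')+\lambda\sum_{\ell\in U}\norm{\psi(\ell)-\psi'(\ell)}.
\]
\end{claim}

\begin{proof}
Place $G$ by $\psi'$. For each leg $\ell$, take the tensor product with a $q\times q$ identity matrix between $\psi'(\ell)$ and $\psi(\ell)$. The price of the result is the right-hand side. Now contract each index $\ell$ of $G$ with the index of its identity matrix at $\psi'(\ell)$. These are linear maps at single sites, and they leave $G$ placed by $\psi$.
\end{proof}

\subsection{The Price of a Type}

Let $\Delta=\delta(\set{\pm e_1,\dots,\pm e_D})$. Since $2D\le\lambda^3$, \eqref{eq:width} and \eqref{eq:L} give
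\begin{equation}
\label{eq:Delta}
\Delta\le6\sqrt{\log\lambda},\qquad\Delta L\le0.06\,\lambda.
\end{equation}
For a type $\tau$, let $T_\tau$ be the total weight of the paths of type $\tau$, after the substitution for the $Z$-variables. Define $T_\theta$ for a trace $\theta$ in the same way.

\begin{lemma}
\label{lem:type}
Uniformly over all types $\tau$, we have $H(T_\tau;\phi)\le2d\lambda-m\lambda/3072+o(m\lambda)$.
\end{lemma}

\begin{proof}
Let $j$ be the scale of $\tau$, and write $k=k_j$. Call $i$ \emph{active} if $\norm{p(B_i^*)}\ge\sqrt k/16$. By \eqref{eq:active}, at least $m/3$ indices are active. Define the \emph{centers}
\[
c_i=\frac1{32\sqrt k}\cdot\frac{p(B_i^*)}{\norm{p(B_i^*)}}\quad\text{if $i$ is active},\qquad c_i=0\quad\text{otherwise},
\]
and let $\Gamma=\set{0,c_1,\dots,c_m}$. By \eqref{eq:scales} and \eqref{eq:width}, $\delta(\Gamma)\le d^{-0.26}$.

For a trace $\theta$ of type $\tau$, with pieces $B_1,\dots,B_m$, let $c^\theta$ be the placement that puts the legs of $B_i$ at $c_i$ and all other legs at $0$. Let $c^*$ be this placement for the reference trace. Finally, let
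\[
\psi(\ell)=\rho\,\phi(\ell)+c^*(\ell),\qquad\text{where }\rho=L^{-2}.
\]
Note that $\psi$ depends only on $\tau$. We move the legs from $c^\theta$ to $\psi$, and then to $\phi$. To estimate the distances we use the inequality
\begin{equation}
\label{eq:taylor}
\norm{\alpha w-c}\le\alpha-\ip wc+\frac{\norm c^2}{2\alpha}\qquad(\norm w=1,\ \alpha>0),
\end{equation}
which follows from $\sqrt{\alpha^2+x}\le\alpha+x/(2\alpha)$.

\medskip\noindent\emph{Step 1: summing over nodes.}
By Lemma~\ref{lem:product}, $T_\theta$ is a sum of at most $2^{(m+1)d^{1/4}}$ products $G_0\cdots G_m$. Under $c^\theta$, each factor has all its indices at one site, so each product has price at most $0$. The sum rule gives
\begin{equation}
\label{eq:step1}
H(T_\theta;c^\theta)\le\delta(\Gamma)\,(m+1)\,d^{1/4}=o(m).
\end{equation}

\medskip\noindent\emph{Step 2: moving from $c^\theta$ to $\psi$.}
Apply \eqref{eq:taylor} with $\alpha=\rho$, $w=\phi(\ell)$ and $c=c^\theta(\ell)-c^*(\ell)$, and sum over the legs:
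\[
\sum_\ell\norm{\psi(\ell)-c^\theta(\ell)}\le2d\rho-\sum_{i=1}^m\ip{c_i}{p(B_i)-p(B_i^*)}+\frac1{2\rho}\sum_\ell\norm{c^\theta(\ell)-c^*(\ell)}^2.
\]
We have $p(B_i)=p(M_i)-p(M_{i-1})$. So \eqref{eq:close} and the first item of Lemma~\ref{lem:placement} give $\norm{p(B_i)-p(B_i^*)}\le2D\sqrt{8\varepsilon k}$. The first sum on the right is therefore $O(mD\sqrt\varepsilon)=O(mL^{-1/2})$ in absolute value.

By \eqref{eq:close}, the sets $B_i$ and the sets $B_i^*$ have the same union, and $|B_i^*\setminus B_i|\le8\varepsilon k$. So at most $8\varepsilon km$ legs contribute to the second sum, and each contributes at most $1/k$. The last term is therefore $O(m\varepsilon/\rho)=O(mL^{-5})$. Claim~\ref{cl:move} and \eqref{eq:step1} now give
\[
H(T_\theta;\psi)\le2d\rho\lambda+o(m\lambda).
\]

\medskip\noindent\emph{Step 3: summing over traces.}
The tensor $T_\tau$ is a sum of at most $K^m\le2^{mL^2}$ tensors $T_\theta$. The sites of $\psi$ lie in $\rho\set{\pm e_1,\dots,\pm e_D}+\Gamma$. So the fee in the sum rule is at most
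\[
(\rho\Delta+\delta(\Gamma))\,mL^2\le m(\Delta+1)=o(m\lambda).
\]
Hence
\begin{equation}
\label{eq:step3}
H(T_\tau;\psi)\le2d\rho\lambda+o(m\lambda).
\end{equation}

\medskip\noindent\emph{Step 4: moving from $\psi$ to $\phi$.}
Apply \eqref{eq:taylor} with $\alpha=1-\rho\ge1/2$, $w=\phi(\ell)$ and $c=c^*(\ell)$:
\[
\sum_\ell\norm{\phi(\ell)-\psi(\ell)}\le2d(1-\rho)-\sum_{i=1}^m\Big(\ip{c_i}{p(B_i^*)}-k\norm{c_i}^2\Big).
\]
An inactive index contributes $0$ to the sum on the right, and an active index contributes at least $\frac1{512}-\frac1{1024}=\frac1{1024}$. The total distance is thus at most $2d(1-\rho)-m/3072$. Claim~\ref{cl:move} and \eqref{eq:step3} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Under $\phi$, the tensor $T$ is a product of $d$ identity matrices, each with its two indices at distance $2$. So $H(T;\phi)=2d\lambda$. On the other hand, every path has exactly one type, so $T=\sum_\tau T_\tau$. By the sum rule, Lemma~\ref{lem:type}, \eqref{eq:types} and \eqref{eq:Delta},
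\[
2d\lambda\le2d\lambda-\frac{m\lambda}{3072}+o(m\lambda)+\Delta\cdot\frac{mL}{1000}
\le2d\lambda-m\lambda\Big(\frac1{3072}-\frac1{16000}-o(1)\Big).
\]
This is false for large $q$, which contradicts the assumption made at the start of Section~\ref{sec:predictable}.
\end{proof}

\section{Open Problems}

The most immediate question is whether Theorem~\ref{thm:algebraic} holds for syntactically multilinear ABPs. Over $\F_2$, this would extend Theorem~\ref{thm:boolean} to all programs that are read-once on bits. Our proof uses the size of the blocks in an essential way: a piece saves $\Theta(\log q)$, which is only a constant when the program can separate single bits. Jukna's problem \cite[Research Problem 16.14]{Juk12} appears to need a further idea even for large blocks, since a saving of $O(\log N)$ at each of $O(\log N)$ scales cannot give more than $N^{O(\log N)}$.

It would also be good to close the remaining gap in the exponent. The bound is tight for our polynomial, so an improvement needs a different one. Is there a polynomial with set-multilinear circuits of polynomial size that requires set-multilinear ABPs of size $N^{\Omega(\log N)}$, or can every such circuit be simulated in size $N^{o(\log N)}$?

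\end{document}
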